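\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}
\usepackage{paralist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NN}{\textsf{NN}}
\newcommand{\NZNN}{\NN_{\ne0}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\Low}{\mathrm{Low}}
\newcommand{\High}{\mathrm{High}}
\newcommand{\U}{\mathcal{U}}

\title{Comparing Envelopes in Near-Linear Time:\\
Uncertain Nearest Neighbors, Width, and Roundness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Whether an uncertain point can be the nearest neighbor of a query is decided by comparing distance functions with an envelope. Several classical problems in geometric optimization have a similar form. For three decades the best bounds for such comparisons have come from range searching. We show that, for large classes of bivariate semialgebraic functions, these bounds can be replaced by near-linear ones. For any $\eps>0$, we obtain
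\begin{inparaenum}[(i)]
\item a data structure of size $O(n^{1+\eps})$, for $n$ uncertain points in $\R^3$ supported on balls of arbitrary radii, that reports the $t$ possible nearest neighbors of a query in $O((1+t)n^\eps)$ time; and
\item an $O(n^{1+\eps})$-time algorithm for the vertical distance between any two semialgebraic terrains.
\end{inparaenum}
The second result computes the width of a point set in $\R^3$, the thinnest annulus containing a planar point set, and the penetration depth of two convex polytopes, each in $O(n^{1+\eps})$ time. The previous bound for these problems was $O(n^{3/2+\eps})$.
\end{abstract}

\section{Introduction}

When the location of a data point is imprecise, its distance from a query is known only to lie between two values. The point is a candidate for being the nearest neighbor ($\NN$) if its smallest possible distance is less than the largest possible distance of every other point. Agarwal et al.~\cite{AAH16} asked whether searching among such points is inherently harder than searching among precise ones. They showed that for disks in the plane it is not much harder, although the associated Voronoi diagram can have cubic size. Their solution uses the linear size of planar weighted Voronoi diagrams, and it does not extend to three dimensions.

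The obstacle is a familiar one. A three-dimensional query can be reduced to asking whether one surface passes below another. Each surface may have only $n$ faces while their overlay has $n^2$. The same difficulty governs the computation of width and of roundness. In each case the known algorithms treat the faces as unrelated objects and apply range searching, at a polynomial cost per face. This paper shows that this cost can be avoided.

\subsection{Problem definition}

A semialgebraic set has \emph{complexity} at most $b$ if it is a Boolean combination of sign conditions on at most $b$ polynomials of degree at most $b$. The complexity of a function $f$ with values in $[-\infty,\infty]$ is that of the set $\{(z,y)\mid y>f(z)\}$. As in~\cite{AAH16}, we use the real RAM in which the roots of a constant-degree polynomial can be found in $O(1)$ time. Hidden constants depend on $\eps$ and on the complexity of the input objects.

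\paragraph{Nonzero \NN{}s.}
Let $P_1,\dots,P_n$ be independent uncertain points in $\R^3$. The density of $P_i$ is positive exactly on a ball with center $c_i$ and radius $r_i>0$. Put $\Delta(q)=\min_j(\|q-c_j\|+r_j)$. The points that are nearest to $q$ with positive probability form the set
\begin{equation}\label{eq:nz}
\NZNN(q)=\{P_i \mid \|q-c_i\|-r_i<\Delta(q)\};
\end{equation}
see \cite[Section 2.1]{AAH16}. We wish to preprocess the points so that this set can be reported quickly.

\paragraph{The gap between two envelopes.}
A \emph{red patch} is a function $f\colon\R^2\to\R\cup\{+\infty\}$ of constant complexity that is finite and continuous on an open set, its \emph{domain}, and is $+\infty$ elsewhere. A \emph{blue patch} is the negative of a red patch. For families $P$ of red patches and $H$ of blue patches, we wish to compute
\[
\gap(P,H)=\inf_{z\in\R^2}\Bigl(\min_{f\in P}f(z)-\max_{g\in H}g(z)\Bigr).
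\]

A red function $f$ \emph{beats} $f'$ at $z$ if $f(z)<f'(z)$. For blue functions the inequality is reversed. The pair $(f,f')$ is \emph{inverted} if, for some $x$ and some $y<y'$, $f'$ beats $f$ at $(x,y)$ and $f$ beats $f'$ at $(x,y')$. A family $f_1,\dots,f_n$ is \emph{ordered} if no pair $(f_i,f_j)$ with $i<j$ is inverted. This is a total monotonicity condition along vertical lines.

A \emph{semialgebraic terrain} of size $n$ is a continuous function on $\R^2$, or on a fixed rectangle, given by a partition of its domain into $n$ faces on each of which it has constant complexity. The faces may be curved. We will see that every terrain gives rise to an ordered family.

\subsection{Previous work}

\paragraph{Nonzero \NN{}s.}
For disks in the plane, \cite{AAH16} achieves near-linear space and $O(\log n+t)$ query time, where $t$ is the output size. For balls in $\R^3$, linearization leads to halfspace range searching in $\R^5$. With near-linear space, this gives query time about $\sqrt n$~\cite{Mat92}. Recently, Agarwal, Katz, and Sharir~\cite{AKS26} studied homothets of a convex body in $\R^3$ under the corresponding metric, for which the query time with near-linear space is about $n^{2/3}$.

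\paragraph{Terrains, width, and roundness.}
Chazelle et al.~\cite{CEGS94} computed the vertical distance between two polyhedral terrains in $O(n^{4/3+\eps})$ time. The same authors computed the width of a point set in $\R^3$ in $O(n^{8/5+\eps})$ time~\cite{CEGS93}. Agarwal and Sharir~\cite{AS96} gave $O(n^{3/2+\eps})$ expected time for the width and for the minimum-width annulus. The same bound holds for the penetration depth of convex polytopes~\cite{AGH00}. To our knowledge, these exponents have not been improved since.

\paragraph{Lower bounds.}
Hopcroft's problem asks whether any of $n$ points lies on any of $n$ lines. Erickson~\cite{Eri96} proved an $\Omega(n^{4/3})$ lower bound for it in a restricted model. It is a special case of the gap problem for general patches, so some hypothesis on the patches is needed; see Section~\ref{sec:gap}.

\subsection{Our results}

For any fixed $\eps>0$ we prove the following. All the algorithms are deterministic.
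\begin{compactenum}[\quad(i)]
\item Additively weighted $\NN$ queries in $\R^3$ can be answered in $O(n^\eps)$ time, and $\NZNN$ queries among balls in $O((1+t)n^\eps)$ time, with $O(n^{1+\eps})$ space and preprocessing time.
\item The gap between two ordered families of $n$ patches, and hence the vertical distance between two semialgebraic terrains, can be computed in $O(n^{1+\eps})$ time.
\end{compactenum}
Both results come from one structural theorem, as follows.

\paragraph{The structure of conflicts.}
Say that $f$ and $g$ \emph{conflict} if $f<g$ somewhere. An extremal point--line incidence graph is sparse, yet it is an expander in a strong sense. In Section~\ref{sec:structure} we prove that the conflict graphs of our problems cannot have both properties. In a sparse expanding graph we find one surface of constant complexity that passes above many red functions and below many blue ones, along paths that must cross. Each crossing is a conflict, and there are too many of them.

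\paragraph{Covering conflicts.}
In Section~\ref{sec:cover} we deduce that, in a sparse instance, all potential conflicts can be covered by subproblems that are smaller by a factor of $r$ and whose total size is larger only by a factor of $r^\eps$.

\paragraph{Algorithms.}
Recursion on these covers gives (i) in Section~\ref{sec:ds} and (ii) in Section~\ref{sec:gap}. Besides width, roundness, and penetration depth, we obtain weighted farthest-neighbor queries in any smooth semialgebraic norm on $\R^3$, and closest pairs in $L_p$ metrics. The constants are large, and we make no attempt to estimate them.

\section{The structure of conflicts}\label{sec:structure}

We treat three settings together. In each, red and blue \emph{objects} are points of semialgebraic parameter sets in some $\R^D$.
\begin{compactitem}
\item \emph{Ordered case.} An object is a patch of its color, of complexity at most a fixed constant, together with a real number, its \emph{rank}. Put $\Sigma=\R^2$. Two objects of one color \emph{clash} if they can be named $p,p'$ so that $\rank(p)\le\rank(p')$ and $(p,p')$ is inverted.
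\item \emph{Affine case.} An object is an affine function on $\R^3$, restricted to the boundary $\Sigma$ of a fixed strictly convex semialgebraic body $K$.
\item \emph{Weighted case.} A red object $(c,w)$ and a blue object $(q,\tau)$ are points of $\R^3\times\R$. They conflict if $\|q-c\|+w<\tau$.
\end{compactitem}
In the first two cases, write $f_p$ and $g_h$ for the functions of a red object $p$ and a blue object $h$. They conflict if $f_p(z)<g_h(z)$ for some $z\in\Sigma$. In the last two cases nothing clashes. A constant is \emph{absolute} if it depends only on the setting.

Let $\pi$ be a probability distribution on finitely many conflicting pairs $e=(p,h)$, called \emph{edges}, and let $\mu,\nu$ be its marginals. We call $\pi$ \emph{$(\gamma,C,b)$-expanding} if there are finitely supported measures $\hat\mu,\hat\nu$ of total mass at most $1$ such that
\begin{equation}\label{eq:exp}
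\pi(A\times B)\le C\bigl(\hat\mu(A)+1/b\bigr)^\gamma\bigl(\hat\nu(B)+1/b\bigr)^\gamma
\end{equation}
for all sets $A,B$ of complexity at most $b$.

\begin{theorem}\label{thm:dense}
In each of the three cases, and for every $\gamma\in(1/2,1)$, the following holds for all large $b$. Let $\pi$ be $(\gamma,2,b)$-expanding, and let $(p,h)$ and $(p',h')$ be independent random edges. Then one of the events ``$p$ conflicts with $h'$'', ``$p$ clashes with $p'$'', and ``$h$ clashes with $h'$'' has probability at least $1/b$.
\end{theorem}

A \emph{bad sequence} is a sequence of $(\gamma,C,b)$-expanding distributions, with $\gamma$ and $C$ fixed and $b\to\infty$, along which all three probabilities tend to $0$. It suffices to show that there is no bad sequence. In this section, $O(1)$, $\Omega(1)$, and $o(1)$ refer to a bad sequence, and we pass to subsequences without comment. Every edge has mass $o(1)$, because $\pi(e)^2$ is at most the first probability.

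\subsection{Rows and columns}

We use quantifier elimination and cylindrical decomposition~\cite{BPR06}, and the following form of the cutting lemma~\cite{CEGS91}. Given a finitely supported distribution on subsets of $\R^D$ of complexity at most $\Delta$, and given $\rho>0$, there is a partition of $\R^D$ into cells, each of which is crossed (met but not contained) by the random set with probability at most $\rho$. The number of cells depends only on $D,\Delta,\rho$, and \emph{their complexity depends only on $D$ and $\Delta$}.

\begin{lemma}\label{lem:exp}
Partition the two parameter spaces into cells so that every union of cells has complexity at most $b$. For fixed $\delta\in(0,1)$, and for any $O(1)$ products $X_i\times Y_i$ of unions of cells,
\[
\pi\Bigl(\bigcup_i X_i\times Y_i\Bigr)\le 2\delta+C\delta^{-2}\sum_i\bigl(\mu(X_i)\nu(Y_i)\bigr)^\gamma+o(1).
\]
\end{lemma}
\begin{proof}
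Discard the red cells with $\mu(A)<\delta\hat\mu(A)$ and the blue cells with $\nu(B)<\delta\hat\nu(B)$. This removes edges of mass at most $2\delta$. Apply \eqref{eq:exp} to what remains of each product.
\end{proof}

The next lemma is a form of the semialgebraic regularity lemma (cf.~\cite{FPS16}).

\begin{lemma}\label{lem:reg}
Consider the conflict relation together with any $O(1)$ binary relations of absolute complexity between objects of the same color. There are partitions as in Lemma~\ref{lem:exp}, into cells of absolute complexity, with the following property. With probability $1-o(1)$, each relation is constant on the product of the cells of two independent random objects of the appropriate colors.
\end{lemma}
\begin{proof}
For one relation $R(x,y)$, cut the $x$-space using the random set $R(\cdot,y)$. Let $A$ be the cell of a random $x$. Cut the $y$-space using the two random sets of those $y$ for which $R(\cdot,y)$ is true on all of $A$, and false on all of $A$. Then $R$ is constant on a random product of cells with probability $1-O(\rho)$. For several relations, choose the relation at random in each of the two rounds. Overlay the two partitions obtained in each space, and let $\rho\to0$ sufficiently slowly.
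\end{proof}

Until Section~\ref{sec:weighted} we are in the ordered or the affine case. The set on which $f_p<g_h$ is open. We can therefore give each edge $e$ a \emph{witness} $z(e)$ in this set so that the witnesses are distinct and, in the ordered case, have distinct $x$-coordinates. Let $\lambda$ be the distribution of $z(e)$.

Given partitions from Lemma~\ref{lem:reg}, call the red cells \emph{rows} and the blue cells \emph{columns}. An edge $e$ has a row $A(e)$ and a column $B(e)$. Put
\[
f_A=\inf_{p\in A}f_p,\qquad g_B=\sup_{h\in B}g_h .
\]
These functions have absolute complexity and satisfy:
\begin{compactenum}[\quad(T1)]
\item $f_{A(e)}<g_{B(e)}$ at $z(e)$.
\item For an independent row $A$ and column $B$, with probability $1-o(1)$, $f_A\ge g_B$ everywhere.
\item Every row has mass $o(1)$. (By (T1), a row of mass $c$ makes (T2) fail with probability at least $c^2$.)
\item If $(f_A,f_{A'})$ is inverted, then so is $(f_p,f_{p'})$ for some $p\in A$ and $p'\in A'$.
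\end{compactenum}
For (T4), which holds in any coordinates on $\Sigma$, choose $p'$ to beat $f_A$ at the lower point and $p$ to beat $f_{A'}$ at the upper point. The colors can be exchanged by replacing $(f,g)$ with $(-g,-f)$.

We first show that, for one of the colors, witnesses are spread out.

\begin{lemma}\label{lem:spread}
For every $t_0$ there is an $r$, depending only on $t_0,\gamma,C$, with the following property. Let $\Psi$ be a family of $O(r\log r)$ subsets of $\Sigma$, each of $\lambda$-mass at most $2/r$, whose union has mass $1-o(1)$. After possibly exchanging the colors, there are $\psi_1,\dots,\psi_{t_0}\in\Psi$ and a set $X$ of rows with $\mu(X)=\Omega(1)$ such that, uniformly over $A\in X$ and $i\le t_0$,
\[
\pi\Bigl(z(e)\in\psi_i\setminus\bigcup_{j\ne i}\psi_j \Bigm| A\Bigr)=\Omega(1).
\]
\end{lemma}
\begin{proof}
Put $\eta=1/(16t_0^2)$. Let $X_\psi$ be the set of rows with $\pi(z(e)\in\psi\mid A)\ge\eta$, and let $Y_\psi$ be the corresponding set of columns. Both have mass at most $2/(\eta r)$. Since $2\gamma>1$, Lemma~\ref{lem:exp} with $\delta=1/10$ gives $\pi(\bigcup_\psi X_\psi\times Y_\psi)\le1/3$ if $r$ is large.

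For each edge whose witness is covered, choose $\psi(e)\ni z(e)$. By symmetry, we may assume that the edges with $A(e)\notin X_{\psi(e)}$ have mass at least $1/4$. The rows in which these edges have conditional mass at least $1/8$ then have total mass at least $1/8$. In such a row, draw $t_0$ of these edges independently. For $i\ne j$, the probability that $z(e_j)\in\psi(e_i)$ is at most $8\eta$. So with probability at least $1/2$ this happens for no pair. There are only $O(1)$ tuples $(\psi(e_i))_i$. Apply the pigeonhole principle to them, first within each row and then over the rows.
\end{proof}

\subsection{The crossing lemma}

The following lemma is the heart of the paper. It assumes an order on the rows only.

\begin{lemma}\label{lem:cross}
For all $\gamma$ and $\Delta$ there is an integer $t$ such that the following cannot hold along a bad sequence. There are an injection $\varphi\colon\R^2\to\Sigma$, intervals $\Theta_1<\dots<\Theta_t$, and a set $X$ of rows with $\mu(X)=\Omega(1)$, linearly ordered by $\prec$, such that:
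\begin{compactenum}[\quad(i)]
\item all functions $f_A\circ\varphi$ and $g_B\circ\varphi$ have complexity at most $\Delta$;
\item $\pi(z(e)\in\varphi(\Theta_j\times\R)\mid A)=\Omega(1)$, uniformly over $A\in X$ and $j\le t$;
\item the pairs $A\prec A'$ for which $(f_A\circ\varphi,f_{A'}\circ\varphi)$ is inverted have $(\mu\times\mu)$-mass $o(1)$.
\end{compactenum}
\end{lemma}

\begin{proof}
We work in the coordinates given by $\varphi$. Steps 3 and 4 produce two constants $c_0\in(0,1]$ and $K_0\ge1$ that depend only on $\Delta$. Put
\[
\beta=2\gamma-1,\quad \xi=\frac{c_0}{100},\quad
k=\Bigl\lceil\frac{200K_0}{c_0}\Bigr\rceil,\quad
u=\Bigl\lceil\frac{48K_0}{c_0}\Bigr\rceil .
\]
Choose an integer $r$ with $r^{\beta/2}\ge8u$. Put $M=3r^2/\beta$, choose an integer $J\ge\xi^{-2}\ln(M2^r)$, and set $t=k^J$.

Steps 1 and 2 find a scale at which the edges look like a $u\times k$ grid. They are related in spirit to density-increment arguments for forbidden $0$--$1$ matrices (cf.~\cite{MT22,GL26}). Steps 3--5 find a crossing in this grid.

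\medskip\noindent\textbf{Step 1: a scale at which columns branch.}
Define a distribution $\pi'$ as follows. Choose a row from $\mu'=\mu(\cdot\mid X)$, choose $j\le t$ uniformly, and choose an edge of that row with witness over $\Theta_j$, according to $\pi$. By (ii), $\pi'\le C_1\pi$ with $C_1=O(1)$. Call the pair $(B(e),j)$ the \emph{strand} of $e$.

Give each $A\in X$ the position $\mu'\{A'\mid A'\prec A\}\in[0,1)$. A \emph{level-$i$ interval} consists of the rows whose positions lie in one $r$-adic interval of length $r^{-i}$. It has $r$ children at level $i+1$. Let $I_i(e)$ be the level-$i$ interval containing $A(e)$. Fix a large $L\ge7$. By (T3), every level-$L$ interval has $\mu$-mass at most $2r^{-L}$.

We claim that, with $\pi'$-probability at least $0.9$,
\begin{equation}\label{eq:branch}
\pi'(I_L(e)\mid\text{strand of }e)\le r^{-\beta L}.
\end{equation}
Ignore the strands $(B,j)$ of mass less than $\nu(B)/(100t)$; their total mass is at most $0.01$. For a level-$L$ interval $I$, let $Y_I$ be the set of columns having a remaining strand that gives $I$ conditional mass greater than $r^{-\beta L}$. Then
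\[
\nu(Y_I)\le 100\,tC_1r^{\beta L}\mu(I).
\]
By Lemma~\ref{lem:exp} with $\delta=1/(100C_1)$,
\[
\pi'\Bigl(\bigcup_I I\times Y_I\Bigr)\le0.02+O\bigl(r^{L}r^{(\beta-2)\gamma L}\bigr)+o(1)
=0.02+O\bigl(r^{-\beta(1-\gamma)L}\bigr)+o(1).
\]
The hidden constant is independent of $L$, so the claim holds for large $L$.

Condition on the strand of $e$ and on $I_i(e)$, and let $q_1,\dots,q_r$ be the probabilities of the children. Call a child \emph{heavy} if its probability is at least $r^{-2}$, and call level $i$ \emph{rich} for $e$ if at least $u$ children are heavy. Put $Z_i(e)=\sum_l\sqrt{q_l}$. Then $Z_i\le\sqrt r$ always, and $Z_i\le\sqrt u+1\le2\sqrt u$ if level $i$ is not rich.

Summing over one level at a time shows that
\[
\pi'(I_L(e)\mid\text{strand of }e)^{-1/2}\Big/\prod_{i<L}Z_i(e)
\]
has expectation $1$. So it is at most $10$ with probability at least $0.9$. If this bound and \eqref{eq:branch} both hold, and $N$ levels are rich, then
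\[
r^{\beta L}\le100(4u)^Lr^N\le r^{\beta L/2+N}.
\]
Thus $N\ge\beta L/2$ with probability at least $0.8$. Hence we can fix a level $i$ that is rich with probability at least $\beta/3$.

\medskip\noindent\textbf{Step 2: a window.}
For each rich pair (strand, level-$i$ interval), fix a set $\sigma\subseteq\{1,\dots,r\}$ indexing $u$ heavy children. Define $\pi''$ as follows. Choose such a pair from $\pi'$ conditioned on richness, choose a child in $\sigma$ uniformly, and choose an edge of the strand in that child according to $\pi'$. Then $\pi''\le M\pi'$.

In particular, $\pi''(A,j)\le M\mu'(A)/t$. Writing $\mathsf H$ for entropy under $\pi''$, we obtain
\[
\mathsf H(A,j)\ge\ln(t/M)+\mathsf E\ln\bigl(1/\mu'(A)\bigr)\ge\ln(t/M)+\mathsf H(A).
\]
Since $\sigma$ takes at most $2^r$ values, $\mathsf H(j\mid A,\sigma)\ge J\ln k-J\xi^2$. Let $j_1,\dots,j_J$ be the base-$k$ digits of $j-1$, the most significant first. By the chain rule, some $l$ satisfies
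\[
\mathsf H(j_l\mid A,\sigma,j_1,\dots,j_{l-1})\ge\ln k-\xi^2 .
\]

A \emph{window} is a value of $(I_i,\sigma,j_1,\dots,j_{l-1})$. There are $O(1)$ windows. By Markov's inequality, those within which $\mathsf H(j_l\mid A)\ge\ln k-2\xi^2$ have total mass at least $1/2$. Choose one of mass $\Omega(1)$, and let $\omega$ be $\pi''$ conditioned on it. Then $\omega\le O(1)\,\pi$.

Call the $u$ children selected by $\sigma$ \emph{blocks}; they are ordered by $\prec$. The $k$ values of $j_l$ give $k$ disjoint intervals of the $x$-axis, called \emph{slabs}, each being the convex hull of the corresponding $\Theta_j$. Every edge of $\omega$ has a block and a slab, and:
\begin{compactenum}[\quad(W1)]
\item Given the strand, the slab is determined and the block is uniformly distributed.
\item The distribution of (row, slab) is within total variation distance $\xi$ of the one in which the row has the same law and the slab is uniform and independent.
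\end{compactenum}
Property (W1) holds by construction, and (W2) is Pinsker's inequality. In the rest of the proof, mass refers to $\omega$.

\medskip\noindent\textbf{Step 3: a separating surface.}
The functions of complexity at most $\Delta$ form a semialgebraic family, which we regard as a set of parameter points. A column $B$ defines the subset $\{f\mid f<g_B\text{ somewhere}\}$. Apply the cutting lemma to these subsets with $\rho=1/20$. Some cell $\U$ contains $f_{A(e)}$ with probability at least $c_0$, where $c_0$ depends only on $\Delta$. Put $\Phi=\inf_{f\in\U}f$.

Call $B$ \emph{exposed} if $g_B>\Phi$ somewhere. By (T2), the columns whose subsets contain $\U$ have mass $o(1)$. The exposed columns therefore have mass at most $1/10$. Define
\[
\Low(A)=\{f_A<\Phi\},\qquad \High(B)=\{g_B>\Phi\}.
\]
By (T1), $z(e)\in\Low(A(e))$ if $B(e)$ is not exposed, and $z(e)\in\High(B(e))$ if $f_{A(e)}\in\U$.

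\medskip\noindent\textbf{Step 4: low paths.}
Cylindrical decomposition splits each set $\Low(A)$ or $\High(B)$ into at most $K_0$ \emph{pieces}, where $K_0$ depends only on $\Delta$. A piece is a continuous graph or a band over a \emph{base}, which is a point or an open interval.

Call a slab \emph{good} if edges with exposed columns carry at most half of its mass. The other slabs have total mass at most $1/5$, so by (W2) they form at most a $1/5+\xi$ fraction of all slabs. By (W2) again, the edges with $f_{A(e)}\in\U$ and a good slab have mass at least $c_0(4/5-\xi)-\xi\ge c_0/2$.

Call $e$ \emph{terminal} if its slab contains an endpoint of the base of a piece of $\Low(A(e))$. By (W2), the terminal edges have mass at most $2K_0/k+\xi\le c_0/50$.

Call a pair (block, slab) \emph{barred} if its slab is good, its mass is at least $c_0/(10uk)$, and at most a quarter of its mass is terminal. Each of the last two conditions excludes mass at most $c_0/10$. Call $e$ \emph{marked} if $f_{A(e)}\in\U$ and its pair is barred. The marked edges thus have mass at least $c_0/4$.

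In a barred pair, (W1) shows that at least half of the mass has unexposed columns. So at least a quarter is both unexposed and nonterminal. For such an edge, the piece of $\Low(A(e))$ containing $z(e)$ extends over the whole slab. We conclude:
\begin{quote}
$(\ast)$ For each barred pair, a set of rows $A$ of mass $\Omega(1)$ in its block has the property that $\Low(A)$ contains the graph of a continuous function over its slab.
\end{quote}

\noindent\textbf{Step 5: the crossing.}
The strands in which marked edges have conditional mass at least $c_0/8$ have total mass at least $c_0/8$. Consider such a strand, with column $B$ and slab $S$. One piece of $\High(B)$ contains marked witnesses of conditional mass at least $c_1=c_0/(8K_0)$. By (W1), each block contributes at most $1/u$. So at least $c_1u/2\ge3$ blocks contribute at least $c_1/(2u)$ each. Fix three of them.

Now draw a strand, two conditionally independent edges $e_1,e_3$ of it, and an independent row $A$. Write $A_1,A_3$ for the rows of $e_1,e_3$. By the preceding paragraph, and by $(\ast)$ for the middle block, the following hold with probability $\Omega(1)$:
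\begin{compactitem}
\item $A_1\prec A\prec A_3$, and $f_{A_1},f_{A_3}\in\U$;
\item $z(e_1)$ and $z(e_3)$ lie in the same piece of $\High(B)$;
\item $\Low(A)$ contains a continuous graph $\Gamma$ over $S$.
\end{compactitem}
Since $A$ is independent of the other choices and $\omega\le O(1)\pi$, by (T2) and (iii) we may also assume that $f_A\ge g_B$ everywhere and that neither $(f_{A_1},f_A)$ nor $(f_A,f_{A_3})$ is inverted.

At $z(e_1)$ we have $f_{A_1}<g_B\le f_A$, whereas on $\Gamma$ we have $f_A<\Phi\le f_{A_1}$. As this pair is not inverted, $z(e_1)$ lies below $\Gamma$. In the same way, $z(e_3)$ lies above $\Gamma$. The part of their piece over $S$ is connected, so it meets $\Gamma$. At a common point $f_A<\Phi<g_B$, a contradiction.
\end{proof}

\subsection{Ordered case}

Take $t$ from Lemma~\ref{lem:cross}, with $\Delta$ the absolute bound on the complexity of the functions $f_A$ and $g_B$. Take $r$ from Lemma~\ref{lem:spread} with $t_0=t$. Let $\Psi$ be a partition of the plane into $r$ vertical strips, each of $\lambda$-mass at most $2/r$. Apply Lemma~\ref{lem:reg} with the relations ``$\rank(p)\le\rank(p')$'' and ``$(p,p')$ is inverted'', in both colors.

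Lemma~\ref{lem:spread} gives condition (ii) of Lemma~\ref{lem:cross}, with $\varphi$ the identity. Order the rows by the ranks of arbitrary representatives. For all but an $o(1)$ mass of the pairs $A\prec A'$, both relations are constant on $A\times A'$ and some pair in $A\times A'$ does not clash. Then no pair in $A\times A'$ is inverted, and (T4) gives condition (iii). Hence there is no bad sequence.

\subsection{Affine case}

Here we have to find the coordinates $\varphi$. They will be longitude and latitude about a suitable axis.

A \emph{frame} consists of linearly independent affine functions $\xi,\zeta$ on $\R^3$ and pairwise disjoint \emph{boxes} $Q_0,\dots,Q_{t+1}$, each defined by five linear inequalities, such that:
\begin{compactenum}[\quad(a)]
\item any three points from $Q_0,Q_1,Q_{t+1}$, respectively, have a convex combination with positive coefficients at which $\xi=\zeta=0$;
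\item there are intervals $\Theta_1<\dots<\Theta_t$ with $\xi>0$ and $\zeta/\xi\in\Theta_j$ on $Q_j$, for $1\le j\le t$.
\end{compactenum}

\begin{lemma}\label{lem:frame}
For every $t$ there is a $t_0$ with the following property. Let $F_1,\dots,F_{t_0}$ be affine functions on $\R^3$, any four of them linearly independent. Then there is a list of frames, of length bounded in terms of $t$, such that whenever points $z_1,\dots,z_{t_0}$ satisfy $F_i(z_i)<0<F_i(z_j)$ for all $i\ne j$, some frame in the list has one of these points in each box.
\end{lemma}

\begin{proof}
We first pass to a rapidly increasing subsequence. Such subsequences are known to exist (cf.~\cite{BLN17,Por18}); we include the short argument.

Write $[ijkl]$ for the determinant of $F_i,F_j,F_k,F_l$. By Ramsey's theorem, we may assume that it is positive whenever $i<j<k<l$. Let $U<a<b<c<d<V$, where $U$ and $V$ are increasing lists of $s$ and $2-s$ indices. Abbreviate $[UabV]$ to $[ab]$. The Pl\"ucker relation gives
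\[
\chi(a,b,c,d):=\frac{[ac][bd]}{[ab][cd]}=1+\frac{[ad][bc]}{[ab][cd]}>1 .
\]
For five middle indices we have $(\chi(a,b,c,d)-1)(\chi(b,c,d,e)-1)=\chi(a,b,d,e)>1$, so one of the two values of $\chi$ on the left exceeds $2$. By Ramsey's theorem again, we may therefore assume that $\chi\ge2$ always, for $s=0,1,2$.

Let $a_1<a_2<a_3$ be the first three indices and $b_3<b_2<b_1$ the last three. For any other index $i$ and for $0\le s\le3$, put
\[
c_{is}=[a_1\dots a_s\,i\,b_{3-s}\dots b_1]>0 .
\]
These are four independent linear functionals of $F_i$, as evaluation at $F_{a_1},F_{a_2},F_{a_3}$ shows. Hence $F_i=\sum_sc_{is}G_s$ for a basis $G_0,\dots,G_3$ of the affine functions. The inequality $\chi\ge2$ says that $c_{i,s+1}/c_{is}$ at least doubles from one $i$ to the next. Keep every fifth index and renumber, so that these ratios grow by factors of at least $32$.

Fix an index $j$ other than the first and the last, and put $T_s(i)=c_{is}G_s(z_j)$. Let $T_l(j)$ be the most negative term of $F_j(z_j)<0$. Then every term $T_s(j)$ is at most $3|T_l(j)|$. Since $F_{j\pm1}(z_j)>0$, there are indices $l^\pm$ with $T_{l^\pm}(j\pm1)\ge|T_l(j\pm1)|/3$. The growth of the ratios forces $l^-<l<l^+$. Put
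\[
X=-\frac{G_{l^-}}{G_l},\quad Y=-\frac{G_{l^+}}{G_l},\quad
x_i=\frac{c_{il}}{c_{il^-}},\quad y_i=\frac{c_{il}}{c_{il^+}} .
\]
The $x_i$ increase and the $y_i$ decrease, by factors of at least $32$. We have shown that $z_j$ lies in the box
\[
G_l<0,\qquad x_{j-1}/3\le X\le3x_j,\qquad y_{j+1}/3\le Y\le3y_j .
\]

There are four possible triples $(l^-,l,l^+)$. Choose multiples of three $j_0<\dots<j_{t+1}$ with the same triple, and let $Q_0,\dots,Q_{t+1}$ be their boxes. From one box to the next, $X$ strictly increases and $Y$ strictly decreases. Rescale $X$ and $Y$ so that $x_{j_t+1}=y_{j_1-1}=1$. Then
\[
X<\tfrac1{10},\ Y>10\ \text{ on }Q_0;\qquad
X,Y<\tfrac1{10}\ \text{ on }Q_1,\dots,Q_t;\qquad
X>10,\ Y<\tfrac1{10}\ \text{ on }Q_{t+1}.
\]
All these coordinates are positive. So, in the $XY$-plane, $(1,1)$ is interior to every triangle with vertices from $Q_0,Q_1,Q_{t+1}$. The affine functions $\xi=-G_l(1-X)$ and $\zeta=-G_l(1-Y)$ now satisfy (a) and (b). The frame is determined by the triple and the chosen indices, which bounds the length of the list.
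\end{proof}

Consider a bad sequence. Take $t$ from Lemma~\ref{lem:cross}, with $\Delta$ a large absolute constant. Then take $t_0$ from Lemma~\ref{lem:frame} and $r$ from Lemma~\ref{lem:spread}.

Let $N\subset\Sigma$ be a $(1/r)$-net of $\lambda$ for open halfspaces~\cite{HW87}, of size $O(r\log r)$ and with three-dimensional convex hull. Let $\Psi$ consist of the open caps cut off by the $O(r\log r)$ facets of this hull. Each cap has mass at most $1/r$. By strict convexity they cover $\Sigma\setminus N$, which has mass $1-o(1)$. Write each cap as $\{F<0\}$. Perturb the functions $F$, without changing the witnesses in any cap, so that none vanishes at a witness and any four are independent.

Collect the frames given by Lemma~\ref{lem:frame} for all $t_0$-tuples of distinct caps. Keep those whose \emph{axis} $\{\xi=\zeta=0\}$ meets the interior of $K$. Such an axis is a line that meets $\Sigma$ in two poles $z^-,z^+$. Apply Lemma~\ref{lem:reg} with the following relations, for each box $Q$ and each frame, and with their blue analogues:
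\[
\text{``$p$ beats $p'$ somewhere in $Q\cap\Sigma$''},\qquad
f_p(z^-)-f_p(z^+)\le f_{p'}(z^-)-f_{p'}(z^+).
\]
Their number depends on $t$ but their complexity does not, so the choice of $\Delta$ is not circular.

Apply Lemma~\ref{lem:spread}. In each resulting row, draw a witness from each of the $t_0$ sets, and apply Lemma~\ref{lem:frame}. By the pigeonhole principle, we obtain one frame and a set $X$ of rows, with $\mu(X)=\Omega(1)$, such that every box has conditional witness mass $\Omega(1)$ in every row of $X$. By (a) and strict convexity, this frame was kept.

Choose affine coordinates whose first two entries are $\xi,\zeta$, whose origin is interior to $K$, and whose third entry is positive at $z^+$. Let $\varphi(x,y)$ be the point of $\Sigma$ in direction $(1,x,y)$. Conditions (i) and (ii) of Lemma~\ref{lem:cross} hold, the latter by (b). Order $X$ by the values $f_p(z^-)-f_p(z^+)$ of representatives. It remains to check (iii).

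Let $A,A'$ be independent rows of $X$, and let $Q$ be a box. Draw an edge $e=(p,h)$ of $A$ with $z(e)\in Q$, and draw a random object $p'$ of $A'$. With probability $1-o(1)$, $p'$ does not conflict with $h$, and so $p$ beats $p'$ at $z(e)$. The same holds with $A$ and $A'$ exchanged. By Lemma~\ref{lem:reg}, with probability $1-o(1)$, for \emph{all} $(p,p')\in A\times A'$ the affine function $d=f_p-f_{p'}$ takes both signs in each set $Q\cap\Sigma$.

By (a), $d$ then takes both signs on the segment $z^-z^+$. If $A\prec A'$, constancy of the second relation gives $d(z^-)<0<d(z^+)$. A vertical line is mapped by $\varphi$ to a planar convex arc from $z^-$ to $z^+$. An inversion would therefore give the signs $-,+,-,+$ at the consecutive vertices of a convex quadrilateral, which is impossible for an affine function. Now (T4) gives (iii), and there is no bad sequence.

\subsection{Weighted case}\label{sec:weighted}

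Write $c=(\bar c,c_3)$ and $q=(\bar q,q_3)$ with $\bar c,\bar q\in\R^2$. Put
\[
u_p=w+c_3,\quad v_p=w-c_3,\quad u_h=\tau+q_3,\quad v_h=\tau-q_3 .
\]
Then $p$ and $h$ conflict if and only if
\begin{equation}\label{eq:null}
u_p<u_h\quad\text{and}\quad v_p+\frac{\|\bar q-\bar c\|^2}{u_h-u_p}<v_h .
\end{equation}

In a bad sequence, some $u_0$ satisfies $\pi(u_p<u_0<u_h)=\Omega(1)$. Suppose not. Choose distinct points, one in the interval $(u_p,u_h)$ of each edge. Split the line, at generic places, into $r$ intervals that each contain mass at most $2/r$ of these points. For all but an $o(1)$ mass of the edges, $u_p$, $u_h$, and the chosen point lie in the same interval. Lemma~\ref{lem:exp} then gives $1\le1/5+O(r^{1-2\gamma})+o(1)$, which is false for large $r$.

Condition on $u_p<u_0<u_h$. For objects on the appropriate sides of $u_0$ and for $z\in\R^2$, put
\[
f_p(z)=\frac{v_p+\|z-\bar c\|^2/(u_0-u_p)}{1+\|z\|^2},\qquad
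g_h(z)=\frac{v_h-\|z-\bar q\|^2/(u_h-u_0)}{1+\|z\|^2}.
\]
Minimizing the difference of the numerators shows that $f_p<g_h$ somewhere if and only if \eqref{eq:null} holds. Under stereographic projection these functions become restrictions of affine functions to the unit sphere, and $f_p>0>g_h$ at the added pole.

The conditioning changes probabilities, and the constant $C$, by $O(1)$ factors. The change of parameters has absolute complexity. We thus obtain a bad sequence in the affine case, which is impossible. This completes the proof of Theorem~\ref{thm:dense}.

\section{Covering the conflicts}\label{sec:cover}

Let $P$ and $H$ be finite nonempty sets of red and blue objects, and let $r$ be a parameter. A red object is \emph{light} if it clashes with at most $|P|/r$ members of $P$. A blue object is \emph{light} if it conflicts with at most $|P|/r$ members of $P$ and clashes with at most $|H|/r$ members of $H$. Light objects need not belong to $P$ or $H$.

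A product $A\times B$ of sets of objects is \emph{small} if $|A\cap P|\le|P|/r$ or, in the ordered case only, if $|B\cap H|\le|H|/r$. In the other two cases $H$ plays no role. Let $\mu_0$ be the uniform distribution on $P$, and fix $\eps\in(0,1/2)$.

\begin{lemma}\label{lem:rect}
There are a constant $b$ and a number $W=O(r^{\eps/3})$, both independent of $P$ and $H$, with the following property. Let $\pi$ be a distribution on finitely many conflicts between light objects. Let $\nu_0$ be a finitely supported measure of mass at most $1$ on blue objects. Then there is a small product $A\times B$, with $A$ and $B$ intersections of $O(\log r)$ sets of complexity at most $b$, such that
\[
W\pi(A\times B)\ge\mu_0(A)+\nu_0(B)+1/r .
\]
\end{lemma}

\begin{proof}
Define $\gamma$ by $2\gamma-1=\eps/9$. Take $b$ from Theorem~\ref{thm:dense}, at least as large as the complexity of the conflict and clash relations. Put $\mu^*=(\mu_0+\mu)/2$ and $\nu^*=(\nu_0+\nu)/2$. We construct nested products $A_i\times B_i$, with masses $\pi_i=\pi(A_i\times B_i)$, and numbers $x_i,y_i\le1$ such that
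\begin{equation}\label{eq:inc}
\mu^*(A_i)\le x_i,\qquad\nu^*(B_i)\le y_i,\qquad\pi_i\ge2^i(x_iy_i)^\gamma .
\end{equation}
Start with the whole spaces and $x_0=y_0=1$. Stop if $x_i\le1/(2r)$, or if $\pi$ conditioned on $A_i\times B_i$ is $(\gamma,2,b)$-expanding. Otherwise, some sets $A,B$ violate \eqref{eq:exp} for this conditional distribution, with
\[
\hat\mu=\mu^*(\cdot\cap A_i)/x_i,\qquad\hat\nu=\nu^*(\cdot\cap B_i)/y_i.
\]
Put $A_{i+1}=A_i\cap A$ and $x_{i+1}=x_i\min\{1,\hat\mu(A)+1/b\}$, and define $B_{i+1}$ and $y_{i+1}$ in the same way. This preserves \eqref{eq:inc}.

Throughout, $x_i\ge1/(2rb)$ and $(x_iy_i)^\gamma\le\pi_i\le2\min\{x_i,y_i\}$. Since $\gamma\le2/3$, it follows that $y_i\ge x_i^2/8$, and so $x_iy_i=\Omega(r^{-3})$. By \eqref{eq:inc}, the process stops after $O(\log r)$ steps. Moreover,
\[
\pi_i\ge\frac{(x_iy_i)^{2\gamma}}{2\min\{x_i,y_i\}}
=\Omega(r^{-\eps/3})\max\{x_i,y_i\}
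\ge\Omega(r^{-\eps/3})\bigl(\mu_0(A_i)+\nu_0(B_i)+1/r\bigr).
\]

If $x_i\le1/(2r)$, the final product is small. Otherwise Theorem~\ref{thm:dense} applies. By averaging, we can fix an edge $(p',h')$ so that one of its three events holds on a $1/b$ fraction of the conditional mass. Accordingly, restrict $A_i$ to the objects that conflict with $h'$, or restrict $A_i$ to those that clash with $p'$, or restrict $B_i$ to those that clash with $h'$. The result is small because $p'$ and $h'$ are light.
\end{proof}

We also need the known fact that pointwise limits of semialgebraic sets are semialgebraic (cf.~\cite{MS94}).

\begin{lemma}\label{lem:limit}
A pointwise limit, along an ultrafilter, of subsets of $\R^D$ of complexity at most $b$ has complexity bounded in terms of $b$ and $D$.
\end{lemma}
\begin{proof}
We may assume that the Boolean formula is fixed, so it suffices to treat the sign of one polynomial. Regard the polynomial as a linear functional of the vector of monomials. If the functionals vanish along the ultrafilter, the limiting sign is zero. Otherwise normalize them and take their limit, which is nonzero. It determines the limiting sign outside its kernel. Inside the kernel, use induction on the dimension.
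\end{proof}

\begin{theorem}\label{thm:cover}
In each of the three cases, for every $\eps\in(0,1/2)$ and all large $r$, there is a $b^*$ with the following property. For all $P$ and $H$, there are at most $r^2$ small products $A_i\times B_i$ of sets of complexity at most $b^*$ such that:
\begin{compactenum}[\quad(i)]
\item every conflict between light objects lies in one of the products;
\item $\sum_i|A_i\cap P|\le r^\eps|P|$;
\item every blue object lies in at most $r^\eps$ of the sets $B_i$.
\end{compactenum}
\end{theorem}

\begin{proof}
We first obtain (i) for a finite nonempty set $E$ of conflicts between light objects, and (iii) for a finite set $Q$ of blue objects. As in~\cite{BG95}, we round a fractional cover by sampling.

Consider the small products of the form in Lemma~\ref{lem:rect}, keeping one for each trace on the finitely many objects involved. Give them weights $w\ge0$ so as to minimize
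\[
\Lambda+\sum w(A\times B)\bigl(\mu_0(A)+1/r\bigr),
\]
subject to the following constraints: each $e\in E$ is covered with weight at least $1$, and for each $h\in Q$ the products with $h\in B$ have weight at most $\Lambda$.

The dual program maximizes the mass of a measure $y$ on $E$. Its constraints are $y(A\times B)\le\mu_0(A)+1/r+\nu_0(B)$ for all the products, where $\nu_0$ is a measure on $Q$ of mass at most $1$. By Lemma~\ref{lem:rect}, the optimum is at most $W$. Hence $\Lambda\le W$, and the total weight $w_0$ lies in $[1,rW]$.

Any $s$ of the products are defined by $O(s\log r)$ polynomials of constant degree in $2D$ variables. The conditions $e\in A\times B$ and $h\in B$ thus cut out $(s\log r)^{O(1)}$ subsets of them, so these ranges have VC-dimension $O(\log r)$.

Sample $O(w_0\log^2r)$ products from the distribution $w/w_0$. By the relative approximation theorem~\cite{LLS01}, with probability at least $3/4$, each range of probability $\alpha$ has sample frequency within $\frac12\max\{\alpha,1/w_0\}$ of $\alpha$. Then $E$ is covered, and each $h\in Q$ lies in $O(W\log^2r)$ sampled sets. By Markov's inequality, $\sum_i\mu_0(A_i)=O(W\log^2r)$ with probability at least $3/4$. For large $r$, these are the required bounds.

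Pad each such cover with empty products to length $\lfloor r^2\rfloor$. Take the limit along an ultrafilter on the pairs $(E,Q)$ that contains, for each pair, the set of all larger pairs. Each required condition involves finitely many objects, so it holds in the limit. Lemma~\ref{lem:limit} bounds the complexity.
\end{proof}

\paragraph{Computing a cover.}
Fix $\eps$ and $r$. In linear time we can compute subsets $P_0\subseteq P$ and $H_0\subseteq H$ of constant size that are $r^{-3}$-approximations for the sets of any prescribed constant complexity~\cite{CM96}. We apply Theorem~\ref{thm:cover} to $P_0$ and $H_0$. Its conclusion is a first-order formula of constant size in the coefficients of the sets $A_i,B_i$, so we can find these sets in $O(1)$ time~\cite{BPR06}. They satisfy
\begin{equation}\label{eq:sizes}
\sum_i|A_i\cap P|\le2r^\eps|P|,\qquad\text{and}\qquad
|A_i\cap P|\le\frac{2|P|}r\ \text{ or }\ |B_i\cap H|\le\frac{2|H|}r .
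\end{equation}
The last alternative is needed only in the ordered case. Lightness now refers to $P_0$ and $H_0$.

\section{Data structures for $\NZNN$ queries}\label{sec:ds}

Let $P$ be a set of $n$ weighted points $(c,w)$. We build a tree. If $n$ is below a suitable constant, the root is a leaf. Otherwise the root stores $P$, $P_0$, and the cover for the weighted case, and it has one recursively built child for each nonempty set $A_i\cap P$.

By \eqref{eq:sizes}, the depth is at most $\log n/\log(r/2)$, and the total size grows by a factor of at most $2r^\eps$ per level. For large $r$, the space and preprocessing time are therefore $O(n^{1+2\eps})$.

\paragraph{Finding the nearest neighbor.}
At a node, compute the minimum $\tau$ of $\|q-c\|+w$ over $P_0$. The object $h=(q,\tau)$ conflicts with no member of $P_0$, so it is light. Every point with a smaller value thus lies in some $A_i$ with $h\in B_i$. We recurse into these children, of which there are at most $r^\eps$, and return the best point found. The search visits $O(n^{2\eps})$ nodes.

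\paragraph{Reporting.}
Suppose we want the $t$ points that conflict with a given $h=(q,\tau)$. If $h$ is light at a node, we recurse as above. Otherwise $h$ conflicts with at least a $1/(2r)$ fraction of the points of that node, and we scan them in $O(t)$ time. Duplicates are removed by marking. Rescaling $\eps$ yields the following.

\begin{theorem}\label{thm:nn}
A set of $n$ points $c_i\in\R^3$ with real weights $w_i$ can be preprocessed in $O(n^{1+\eps})$ time into a data structure of size $O(n^{1+\eps})$ that supports the following queries. Given $q$, it finds a point minimizing $\|q-c_i\|+w_i$ in $O(n^\eps)$ time. Given $q$ and $\tau$, it reports the $t$ points with $\|q-c_i\|+w_i<\tau$ in $O((1+t)n^\eps)$ time.
\end{theorem}

One copy of this structure, with $w_i=r_i$, computes $\Delta(q)$. A second copy, with $w_i=-r_i$, reports the set \eqref{eq:nz}.

\begin{corollary}
A set of $n$ uncertain points in $\R^3$, supported on arbitrary balls, can be preprocessed in $O(n^{1+\eps})$ time and space so that $\NZNN(q)$ can be reported in $O((1+t)n^\eps)$ time, where $t=|\NZNN(q)|$.
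\end{corollary}

\paragraph{Remark.}
Let $\|\cdot\|_*$ be a smooth semialgebraic norm on $\R^3$, such as $L_p$ for rational $p>1$. Its dual unit ball $K$ is strictly convex, and
\[
\|q-c\|_*+w>\tau\iff
\langle z,c\rangle-w<\langle z,q\rangle-\tau\ \text{ for some }z\in\partial K .
\]
This is the affine case. The same tree therefore answers weighted \emph{farthest}-neighbor queries in this norm, within the bounds of Theorem~\ref{thm:nn}.

\section{The gap between two envelopes}\label{sec:gap}

\subsection{Ordered families}

\begin{theorem}\label{thm:gap}
Let $P$ and $H$ be ordered families of red and blue patches, given in order, of total size $n$. Then $\gap(P,H)$ can be computed in $O(n^{1+\eps})$ time.
\end{theorem}

\begin{proof}
The gap is the minimum of $\inf_z(f(z)-g(z))$ over the pairs $(f,g)\in P\times H$, and each pair takes $O(1)$ time. If one family has constant size, we examine all pairs.

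Otherwise, use the indices as ranks, so that no two input patches clash. Compute $P_0$, $H_0$, and $\tau=\gap(P_0,H)$ in linear time. If $\tau=-\infty$, stop. We now modify the patches temporarily, so that the conflicts are exactly the pairs of value less than $\tau$. If $\tau$ is finite, subtract it from all red patches. If $\tau=+\infty$, replace the red patches by $0$ and the blue patches by $1$ on their domains. Neither change creates a clash. Both changes have constant complexity, so $P_0$ and $H_0$ remain approximations, provided they were chosen for a large enough complexity.

Every member of $P$ and $H$ is now light. Compute the cover for the ordered case. Recurse, with the original patches, on each pair $(A_i\cap P,B_i\cap H)$ of nonempty sets. Return the minimum of $\tau$ and the results. This is correct by Theorem~\ref{thm:cover}(i).

By \eqref{eq:sizes}, the product $|P||H|$ drops by a factor of $r/2$ in each call, so the depth is at most $2\log n/\log(r/2)$. By \eqref{eq:sizes} and Theorem~\ref{thm:cover}(iii), the total size grows by a factor of at most $2r^\eps$ per level. For large $r$ the running time is $O(n^{1+3\eps})$, and we rescale $\eps$.
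\end{proof}

\paragraph{Remark.}
Ordering just one of the families would not suffice, short of solving Hopcroft's problem. For a line $\ell$ and a point $q$, take $f(z)=\operatorname{dist}(z,\ell)$ and $g(z)=-2\|z-q\|$. Then $\inf(f-g)=\operatorname{dist}(q,\ell)$, and the blue patches are ordered by the $y$-coordinates of their points.

\subsection{Terrains, width, and roundness}

\begin{theorem}\label{thm:terrain}
Given two semialgebraic terrains $F$ and $G$ of size $n$ on the same domain, $\inf(F-G)$ can be computed in $O(n^{1+\eps})$ time.
\end{theorem}

\begin{proof}
Split each face into $O(1)$ cylindrical cells and keep the open ones. The restrictions of $F$ and $G$ to their cells are red and blue patches. By continuity, their gap is $\inf(F-G)$.

Among the cells of one terrain, consider the relation ``lies below on some vertical line''. Two cells appear in the same order on all vertical lines that meet both, so there is no cycle of length two. In a shortest longer cycle, take the cell whose base ends first. It and its two neighbors meet a common vertical line, so the cycle can be shortened. The relation is thus acyclic, and any linear extension makes the family ordered.

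A plane sweep finds, in $O(n\log n)$ time, the $O(n)$ pairs of cells that become vertically adjacent. A topological sort then gives the order. Apply Theorem~\ref{thm:gap}.
\end{proof}

\begin{corollary}
Each of the following can be computed in $O(n^{1+\eps})$ time:
\begin{compactenum}[\quad(i)]
\item the width of a set of $n$ points in $\R^3$;
\item the infimum of the widths of the annuli containing a set of $n$ points in the plane;
\item the penetration depth of two intersecting convex polytopes in $\R^3$ with $n$ vertices;
\item a closest red--blue pair among $n$ points in $\R^3$ in the $L_p$ metric, for any fixed integer $p\ge1$.
\end{compactenum}
\end{corollary}

\begin{proof}
(i) Let $u(x,y)$ be the unit vector in direction $(x,y,1)$. Let $F$ and $G$ be the maximum and the minimum of $\langle u(x,y),a\rangle$ over the input points $a$. They are terrains of size $O(n)$, obtained from the convex hull in $O(n\log n)$ time. The width is $\inf(F-G)$.

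(ii) Let $F$ and $G$ be the distances to the farthest and to the nearest input point. The two Voronoi diagrams present them as terrains of size $O(n)$.

(iii) Proceed as in (i), with the maximum taken over one polytope and the minimum over the other. Repeat with the polytopes exchanged, and take the smaller value.

(iv) Split the points into halves by a plane $\Pi$ on which the third coordinate is constant, and recurse on each half. For a red point $a$ and a blue point $a'$ on opposite sides,
\[
\|a-a'\|_p=\min_{z\in\Pi}\bigl(\|z-a\|_p+\|z-a'\|_p\bigr).
\]
The remaining pairs therefore give two gap problems, with $f_a(z)=\|z-a\|_p$ and $g_{a'}(z)=-\|z-a'\|_p$. Each family is ordered by the second coordinate, because $|y-\alpha|^p-|y-\alpha'|^p$ is nondecreasing in $y$ whenever $\alpha\le\alpha'$.
\end{proof}

\section{Conclusions}

We have shown that the possible nearest neighbors among uncertain points supported on balls in $\R^3$ can be found with near-linear space and $O(n^\eps)$ time per reported point. The same argument compares two terrains in near-linear time, without constructing their overlay. We close with three questions.
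\begin{compactenum}[(i)]
\item Can the factors $n^\eps$ be replaced by polylogarithmic ones, preferably with practical algorithms?
\item Does Theorem~\ref{thm:nn} hold for every semialgebraic convex distance function in $\R^3$? Our proof uses the Euclidean metric in Section~\ref{sec:weighted}.
\item For which other uncertainty regions in $\R^3$, such as congruent ellipsoids, can $\NZNN$ queries be answered within the same bounds?
\end{compactenum}

\end{document}
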